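\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\Bo}{{\mathcal B}}
\newcommand{\Go}{{\mathcal G}}
\newcommand{\Ko}{{\mathcal K}}
\newcommand{\To}{{\mathcal T}}
\newcommand{\Yo}{{\mathcal Y}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{Embedded eigenvalues and stability of traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity}
\author{Claude}
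\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the linearization of the Gross-Pitaevskii equation at a finite energy traveling wave has no nonzero eigenvalue embedded in its essential spectrum. This holds for every wave of nonzero subsonic speed, in every dimension $N\geq2$, and for every smooth defocusing nonlinearity that is analytic near the background density. No symmetry, minimality or smallness is assumed. We deduce that the number of unstable eigenvalues of a nondegenerate wave equals the Morse index of the energy at fixed momentum, so that all nondegenerate excited waves are orbitally unstable. We also prove local decay for the linearized flow at all minimizers of the energy at fixed momentum.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{nls}
i\p_t\Phi+\Delta\Phi+F(|\Phi|^2)\Phi=0\quad\mbox{in }\R^N,\qquad |\Phi|\to1\ \mbox{ as }|x|\to\infty,
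\end{equation}
with $N\geq2$. It describes superfluids, Bose-Einstein condensates and dark optical solitons. The main examples are the Gross-Pitaevskii equation, where $F(s)=1-s$, and the cubic-quintic equation. We make a single assumption:

\medskip
{\bf (H)} $F\in C^\infty([0,\infty),\R)$ is real analytic near $1$, $F(1)=0$ and $F'(1)=-1$.
\medskip

\noindent The speed of sound is then $v_s=\sqrt2$. With $V(s)=\int_s^1F$, the formally conserved energy and momentum are
$$
E(\Phi)=\int_{\R^N}|\nabla\Phi|^2+V(|\Phi|^2)\,dx,\qquad Q_j(\Phi)=\int_{\R^N}\langle i\p_j\Phi,\Phi\rangle\,dx .
$$
By a {\it traveling wave} we mean a bounded nonconstant solution of
\begin{equation}\label{tw}
ic\,\p_1\psi+\Delta\psi+F(|\psi|^2)\psi=0,\qquad \nabla\psi\in L^2,\quad|\psi|-1\in L^2,\quad 0<c<\sqrt2 .
\end{equation}
Then $\psi(x+cte_1)$ solves (\ref{nls}). Boundedness is automatic in the two main examples; see \cite{CM}.

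The Roberts programme \cite{JR,JPR} asks which traveling waves exist and which of them are stable. Existence is now well understood. Mari\c s \cite{M} obtained waves of all subsonic speeds for $N\geq3$. For the planar Gross-Pitaevskii equation, Bellazzini and Ruiz \cite{BR} obtained almost all these speeds, and Gui, Lai, Qin and Wei \cite{GLQW} all of them. Extending \cite{BGS}, Chiron and Mari\c s \cite{CM} minimized the energy at fixed momentum for general nonlinearities and proved that the set of minimizers is orbitally stable. There are many other waves: configurations of several vortex pairs or rings were constructed in \cite{LW,AHLW}, and excited branches were computed in \cite{CS}.

Two questions then arise. Is it {\it necessary} for stability that a wave minimize the energy at fixed momentum, at least to second order? And do perturbations of a minimizer radiate away? The second is the problem of asymptotic stability raised in \cite{CM}.

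Both questions meet the same obstacle. Identify $\C$ with $\R^2$ and write $J$ for multiplication by $i$. In the moving frame, the linearization of (\ref{nls}) at $\psi$ is $\p_tw=Aw$, where
\begin{equation}\label{A}
A=-JL,\qquad Lw=-\Delta w-cJ\p_1w-F(|\psi|^2)w-2F'(|\psi|^2)\langle\psi,w\rangle\psi .
\end{equation}
The essential spectrum of $A$ is the whole imaginary axis. An embedded eigenvalue $i\omega\neq0$ gives an oscillation that never decays. If its energy is negative, it also accounts for two negative directions of $L$ without producing any instability. For this reason the index formulas of \cite{KKS,CPV,LZ} detect instability only through a parity condition, unless such eigenvalues can be excluded.

The stability results of Lin, Wang and Zeng \cite{LWZ}, Lin and Zeng \cite{LZ}, and Chiron and Pacherie \cite{CP} concern chiefly waves for which $L$ has one negative direction, where this difficulty does not affect the count. Embedded eigenvalues of negative energy are known to be unstable under perturbation of the operator \cite{CPV,LZ}, but this says nothing about a given wave. The analogous problem for solitary waves that vanish at infinity is also difficult, because Kato's theorem on positive eigenvalues does not extend to systems such as (\ref{A}). For ground states we refer to \cite{MS,CGP,LY}; see also the recent preprint \cite{K}, with which we have not been able to make a detailed comparison. We know of no earlier result that excludes embedded eigenvalues for general solutions of (\ref{tw}).

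\medskip
{\bf Main results.} Throughout, $N\geq2$, (H) holds and $\psi$ is an arbitrary traveling wave. In spectral statements, $A$ acts on $\C^2$-valued functions.

\begin{Theorem}\label{T1}
Let $\omega\in\R\setminus\{0\}$.

(i) If $w\in L^2(\{|x|>R\},\C^2)$ satisfies $Aw=i\omega w$ in $\{|x|>R\}$ for some $R>0$, then $w=0$. In particular, $A$ has no nonzero imaginary eigenvalue.

(ii) The operator $\jx^{-3/4}(z-A)^{-1}\jx^{-3/4}$ stays bounded on $L^2$ as $z\to i\omega$ with $\re z\neq0$.
\end{Theorem}

The form $\Bo(w)=\int\langle Lw,w\rangle$ is one half of the Hessian of $E-cQ_1$. We consider it on the linear energy space $X\supset H^1$ defined in (\ref{X}), and put
$$
\To=\{w\in X\mid dQ_j(\psi)w=0,\ 1\leq j\leq N\},\qquad
\Go=\{w\in\To\mid A^kw=0\mbox{ for some }k\}.
$$
Let $n(\psi)$ be the Morse index of $\Bo|_\To$, that is, the Morse index of the energy at fixed momentum. We call $\psi$ {\it nondegenerate} if the null space $\Ko$ of $\Bo|_\To$ lies in the span of $\p_1\psi,\dots,\p_N\psi,J\psi$. Let $X_u$ and $X_s$ be the sums of the generalized eigenspaces of $A$ for the eigenvalues with positive and negative real part. We shall see that $n(\psi)$ and the dimensions of $\Go,X_u,X_s$ are finite. The symbol $\perp$ denotes the $\Bo$-orthogonal complement in $\To$.

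\begin{Theorem}\label{T2}
(i) The number $\dim X_u$ of unstable eigenvalues equals the Morse index of $\Bo$ on $\Go^\perp$.

(ii) If $\psi$ is nondegenerate, then $\Go=\Ko$ and $\dim X_u=n(\psi)$. Thus $\psi$ is spectrally stable if and only if $n(\psi)=0$.

(iii) If $X_u\neq\{0\}$, then $\psi$ is orbitally unstable for the semi-distance
$$d_0(\psi_1,\psi_2)=\|\nabla\psi_1-\nabla\psi_2\|_{L^2}+\|\,|\psi_1|-|\psi_2|\,\|_{L^2}.$$
More precisely, for each integer $s>N/2$ there are $\e>0$ and solutions of (\ref{nls}), with initial data arbitrarily close to $\psi$ in $\psi+H^s$, that reach $d_0$-distance $\e$ from $\{e^{i\gamma}\psi(\cdot-x_0)\mid\gamma\in\R,\ x_0\in\R^N\}$. This applies to every nondegenerate wave with $n(\psi)\geq1$.
\end{Theorem}

\begin{Theorem}\label{T3}
(i) For every $w\in(\Go+X_u+X_s)^\perp$ there are $g(t)\in\Go$ such that $e^{tA}w-g(t)\to0$ weakly in $X$ and strongly in $H^1_{loc}$ as $t\to\pm\infty$.

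(ii) If $n(\psi)=0$, the same holds for every $w\in\To$. This is the case whenever $\psi$ is a local minimizer of $E$ at fixed $Q_1$, and in particular for the waves of \cite[Theorems 1.1 and 1.3]{CM}.
\end{Theorem}

Theorem \ref{T2} answers the first question for all nondegenerate waves. Theorem \ref{T3} answers the second at the linear level, with no nondegeneracy assumption. We do not prove nonlinear asymptotic stability, and we do not address the nondegeneracy of particular waves.

\medskip
{\bf Notation and function spaces.} We write $x=(x',y)$ with $x'=(x_1,\dots,x_{N-1})$, so that $y=x_N$ is transverse to the motion. We put $D=-i\nabla$ and $\jx=(1+|x|^2)^{1/2}$, and $(\cdot,\cdot)$ is the Hermitian product of $L^2$.

By elliptic regularity all derivatives of $\psi$ are bounded. Hence $|\psi|\to1$ and $\nabla\psi\to0$ at infinity. If $N=2$, the degree of $\psi$ at infinity is zero because $\nabla\psi\in L^2$. So there are smooth real functions $\al,\theta$ on $\R^N$ such that $\psi_*=e^{\al+i\theta}$ equals $\psi$ outside a ball $B_0=B(0,R_0)$. We write perturbations as $w=u_1\psi_*+u_2J\psi_*$ and set $U=(u_1,u_2)$. The space $X\subset H^1_{loc}$ is the completion of $C_c^\infty$ for the norm
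\begin{equation}\label{X}
\|w\|_X^2=\|u_1\|_{H^1}^2+\|\nabla u_2\|_{L^2}^2+\|u_2\|^2_{L^2(B_0)} .
\end{equation}

{\bf Some ideas in the proofs.} At infinity the equation $Aw=i\omega w$ has a propagating branch and an evanescent branch. Commutator and Carleman estimates, in the spirit of Froese and Herbst \cite{FH} and Herbst and Skibsted \cite{HS}, show that $w$ decays exponentially. They cannot exclude that $w$ decays at the rate of the evanescent branch.

To exclude this we make $y$ complex. In the variable $\im y$ the equations are hyperbolic, a device that goes back to Lewy \cite{Le}, and the hyperbolic version of (\ref{tw}) has positive energy near the vacuum precisely because $c<v_s$. Finite speed of propagation and the maximum principle then show that decay like $e^{-\kappa|y|}$ forces decay like $e^{-\kappa|x|}$. This step is modeled on the cluster theorem of quantum field theory \cite{Fr}, and is related to the use of complex dilations in \cite{Ba,Si}. But when $c\neq0$, an evanescent wave that decays at rate $\kappa$ along the $y$-axis decays more slowly than $e^{-\kappa|x|}$ in nearby directions. This is the content of inequality (\ref{b}), and it gives the contradiction.

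\section{Traveling waves near infinity}

Put $Y=(\al,\theta)$ and $Z=(\al,\nabla Y)$. For $\omega\in\C$ let
$$
M_\omega(\xi)=\begin{pmatrix}|\xi|^2+2&i(\omega+c\xi_1)\\-i(\omega+c\xi_1)&|\xi|^2\end{pmatrix}.
$$
Outside $B_0$, equation (\ref{tw}) reads
\begin{equation}\label{Y}
M_0(D)Y=G(Z):=\big(\nabla\al\cdot\nabla\al-\nabla\theta\cdot\nabla\theta+F(e^{2\al})+2\al,\ \ 2\nabla\al\cdot\nabla\theta\big).
\end{equation}
By (H), $G$ is holomorphic near $0$ and $G(Z)=O(|Z|^2)$. For the Gross-Pitaevskii equation, a sharper form of the next lemma is due to Gravejat \cite{Gra}.

\begin{Lemma}\label{decay}
Let $\beta=N-\frac14$. After multiplying $\psi$ by a constant of modulus one, we have $|\theta|\leq C\jx^{1-\beta}$ and $|\nabla^kZ|\leq C_k\jx^{-\beta}$ for all $k\geq0$.
\end{Lemma}

{\it Proof.} We know that $Z\in L^2\cap L^\infty$ and that $Z\to0$ at infinity. Define on $\R^N$
$$
f=-\Delta\al+2\al+c\p_1\theta,\qquad g=\nabla\theta+c\al e_1-\im(\bar\psi\nabla\psi)-\tfrac c2(|\psi|^2-1)e_1 .
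$$
Then $|f|+|g|\leq C|Z|^2$ outside $B_0$. By (\ref{tw}), $\Delta\theta+c\p_1\al={\rm div}\,g$ in $\R^N$. Hence
$$
\Big(|\xi|^2+2-\frac{c^2\xi_1^2}{|\xi|^2}\Big)\hat\al=\hat f-\frac{c\xi_1\,\xi\cdot\hat g}{|\xi|^2},\qquad
\widehat{\nabla\theta}=\frac{\xi}{|\xi|^2}\,\xi\cdot(\hat g-c\hat\al e_1).
$$
Since $c^2<2$, we obtain $Z$ from $(f,g)$ by a multiplier $m$ with $|\nabla^km|\leq C_k|\xi|^{-k}$ for all $k$. Such a multiplier is bounded on $L^p$ with any Muckenhoupt $A_p$ weight, with a bound depending on the weight only through its $A_p$ constant \cite[Chapter V]{St}.

Take $p>4N$, so that $\beta p<N(p-1)$, and put $\varrho_\Lambda=\min(\jx,\Lambda)^\beta$. The weights $\varrho_\Lambda^p$ are in $A_p$ uniformly in $\Lambda\geq1$. Thus, for $R>R_0$,
$$
\|\varrho_\Lambda Z\|_{L^p}\leq C_R+C\Big(\sup_{|x|>R}|Z|\Big)\|\varrho_\Lambda Z\|_{L^p}.
$$
Fixing $R$ large and letting $\Lambda\to\infty$ gives $\jx^\beta Z\in L^p$.

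Now regard (\ref{Y}) as a linear elliptic system with smooth bounded coefficients. Interior estimates on unit balls, on which we subtract from $\theta$ its mean, give the bounds on $\nabla^kZ$. As $\beta>1$, integration along rays and spheres shows that $\theta$ tends to a constant with error $O(|x|^{1-\beta})$. We normalize this constant to zero. \fin

From now until the end of the proof of Theorem \ref{T1} (i), we fix $\omega$ and $w$ as in that statement. After enlarging $R_0$, the corresponding function $U$ lies in $H^k(\{|x|>R_0\})$ for all $k$. The time dependent version of (\ref{Y}) has the extra term $(\p_t\theta,-\p_t\al)$ on the left. Linearizing it, we find
\begin{equation}\label{U}
M_\omega(D)U=G'(Z)(u_1,\nabla U)\qquad\mbox{for }|x|>R_0 .
\end{equation}

For $x'\in\R^{N-1}$ and $y\in\C$ let
$$
d(x',y)=\big((\re y)^2+(|x'|-|\im y|)_+^2\big)^{1/2},\qquad {\cal D}_{r,K}=\{(x',y)\mid d(x',y)>r,\ |\im y|<Kr\}.
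$$
Thus $d(x',y)$ is the distance from the origin to the disc $\{(z,\re y)\mid|z-x'|\leq|\im y|\}$.

\begin{Lemma}\label{ext}
For each $K\geq1$ there is $r_K$ such that, for $r\geq r_K$, the functions $Y$ and $U$ have smooth extensions to ${\cal D}_{r,K}$ that are holomorphic in $y$. The extensions for different $r,K$ agree, and
\begin{align}
|U(x',y)|&\leq Ce^{C|\im y|}&&\mbox{on }{\cal D}_{r,K},\label{rough}\\
\|Z(\cdot,y)\|_{H^N(\R^{N-1})}&\leq C|\re y|^{-5/4}&&\mbox{if }|\re y|>r_K,\ |\im y|<K|\re y|.\label{Zs}
\end{align}
\end{Lemma}

{\it Proof.} Let $\chi_r=\chi(\cdot/r)$, where $\chi$ is smooth, vanishes for $|x|\leq\frac12$ and equals $1$ for $|x|\geq1$. For each $s\in\R$ consider the following wave system for a $\C^2$-valued function $\tilde Y=(\tilde\al,\tilde\theta)$ of $(t,x')$:
\begin{equation}\label{wave}
\begin{gathered}
\p_t^2\tilde Y+M_0(D',0)\tilde Y=G(\tilde Z),\qquad\tilde Z=(\tilde\al,\nabla'\tilde Y,-i\p_t\tilde Y),\\
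(\tilde Y,\p_t\tilde Y)|_{t=0}=\big(\chi_rY,\ i\p_y(\chi_rY)\big)(\cdot,s).
\end{gathered}
\end{equation}
We use Lemma \ref{decay}. Since $2(\beta-1)>N-1$, the data are smooth functions of $s$ with values in every $H^k(\R^{N-1})$. Moreover, uniformly in $s$,
$$\|\tilde Z(0)\|_{H^N}\leq Cr^{-\beta+(N-1)/2}\leq Cr^{-5/4}.$$
Because $c^2<2$, the energy
$$
e(t)=\|\p_t\tilde Y\|_{H^N}^2+\|\nabla'\tilde Y\|_{H^N}^2+2\|\tilde\al\|_{H^N}^2+2c\re(\p_1\tilde\theta,\tilde\al)_{H^N}
$$
is equivalent to $\|\tilde Z\|^2_{H^N}$. As $H^N(\R^{N-1})$ is an algebra, $|e'|\leq Ce^{3/2}$ as long as $e$ is small. The norm $\|\tilde\theta\|_{L^2}$ then grows at most linearly. By the standard local theory the solution exists, with $\|\tilde Z\|_{H^N}\leq Cr^{-5/4}$, for $|t|\leq r^{5/4}/C$. This range contains $|t|\leq Kr$ if $r$ is large. The solution is smooth in $(x',s,t)$.

Let $\Xi=(\p_t-i\p_s)\tilde Y$. Since $G$ is holomorphic, $\Xi$ solves the linearization of (\ref{wave}). At $t=0$ we have $\Xi=0$. Where $|(x',s)|>r$ we also have $\p_t\Xi|_{t=0}=G(Z)-M_0(D)Y=0$. The principal part of the system is $\p_t^2-\Delta'$. By finite speed of propagation, $\Xi=0$ whenever $(x',s+it)\in{\cal D}_{r,K}$. This is the Cauchy-Riemann equation, so $Y(x',s+it):=\tilde Y(x',s,t)$ is the required extension.

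We treat the linear system (\ref{U}) in the same way, with coefficients $G'(\tilde Z)$ and data built from $\chi_rU$. These coefficients are annihilated by $\p_t-i\p_s$ in ${\cal D}_{r,K}$, which contains the backward light cone of each of its points. Hence the solution is holomorphic in $y$ there. The linear energy estimate gives (\ref{rough}).

For fixed $x'$, each ${\cal D}_{r,K}$ is a union of vertical segments centered on the real axis. So the extensions agree by the identity theorem. Taking $r$ slightly smaller than $|\re y|$ gives (\ref{Zs}). \fin

\section{Exponential decay}

The Hermitian matrix $M_\omega(\xi',0)$ has the eigenvalues
$$
\la_\pm(\xi')=|\xi'|^2+1\pm\sqrt{1+(\omega+c\xi_1)^2},
$$
and the determinant of $M_\omega$ is the polynomial
\begin{equation}\label{P}
P(\xi)=(\xi\cdot\xi)^2+2\,\xi\cdot\xi-(\omega+c\xi_1)^2=(\xi_N^2+\la_+(\xi'))(\xi_N^2+\la_-(\xi')).
\end{equation}
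We have $\p_1^2\la_\pm=2\pm c^2(1+(\omega+c\xi_1)^2)^{-3/2}>0$, so both $\la_\pm$ are strictly convex. Since $\la_-(0)<0$,
\begin{equation}\label{crit}
\mbox{the only critical value of $\la_-$ is negative.}
\end{equation}
In particular, $\nabla P\neq0$ at the real zeros of $P$. Applying the adjugate $\adj M_\omega(D)$ to (\ref{U}) gives
\begin{equation}\label{PU}
P(D)U={\cal W}U,
\end{equation}
where ${\cal W}$ is a matrix differential operator of order three with coefficients $O(|x|^{-7/4})$.

\begin{Lemma}\label{start}
There is $\delta>0$ such that $e^{\delta|x|}U\in L^2(\{|x|>R_0\})$.
\end{Lemma}

{\it Proof.} For $\delta,\e\in(0,1)$ let $\ph=\delta\jx/(1+\e\jx)$. Then $\nabla\ph=qx$, where $q>0$ and $|\nabla^kq|\leq C_k\delta\jx^{-1-k}$. All constants below are independent of $\e$. We have $P(\xi+i\nabla\ph)=p_1+iqp_2$ with the real symbols
$$
p_1=P-\tfrac12P''(\nabla\ph,\nabla\ph)+|\nabla\ph|^4,\qquad p_2=x\cdot\nabla P-4|\nabla\ph|^2\,x\cdot\xi .
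$$
Let $P_1,P_2$ be the symmetric differential operators with these Weyl symbols. Then
$$
P_\ph:=e^\ph P(D)e^{-\ph}=P_1+\tfrac i2(qP_2+P_2q)+{\cal R}.
$$
The remainder ${\cal R}$ comes from the terms $\nabla^3\ph\,\nabla_\xi^3P$ and $\nabla^2q\,\nabla^2_\xi p_2$, so it has order one and coefficients $O(\jx^{-2})$. For $v\in C_c^\infty(\{|x|>r\})$,
$$
\im(P_\ph v,P_2v)=\tfrac12(i[P_1,P_2]v,v)+\|q^{1/2}P_2v\|^2+\tfrac14([P_2,[P_2,q]]v,v)+\im({\cal R}v,P_2v).
$$
The coefficients of $P_2$ are $O(\jx)$, and each derivative gains a factor $\jx^{-1}$. So the last two terms are $O(r^{-1})\|v\|_{H^3}^2$. Also, $i[P_1,P_2]-|\nabla P|^2(D)$ has order at most six, and its coefficients and their derivatives are $O(\delta^2+\jx^{-1})$. It follows that
$$
\|(\nabla P)(D)v\|^2\leq C\|\jx P_\ph v\|\,\|v\|_{H^3}+C(\delta^2+r^{-1})\|v\|^2_{H^3}.
$$
Moreover $\|P(D)v\|\leq\|P_\ph v\|+C\delta\|v\|_{H^3}$, and $P^2+|\nabla P|^2\geq\langle\xi\rangle^8/C$. For $\delta$ small and $r$ large we conclude that
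\begin{equation}\label{hardy}
\|v\|_{H^4}\leq C\|\jx P_\ph v\| .
\end{equation}

Cutting off at radius $\Lambda$ and letting $\Lambda\to\infty$ extends (\ref{hardy}) to all $v\in H^4$ supported in $\{|x|>r\}$; the error is bounded by the $H^3$ norm of $v$ on $\{|x|>\Lambda\}$. Since $\ph$ is bounded, we may apply (\ref{hardy}) to the components of $e^\ph\chi_{3r}U$. The coefficients of $\jx{\cal W}$ are $O(r^{-3/4})$ on the support of this function, so for large $r$ their contribution is absorbed on the left. The terms containing derivatives of $\chi_{3r}$ are bounded independently of $\e$. Letting $\e\to0$ proves the lemma. \fin

We measure the decay in each direction by
$$
h(x)=\limsup_{\rho\to\infty,\ \tilde x\to x}\frac1\rho\log|U(\rho\tilde x)|\in[-\infty,0),\qquad x\neq0 .
$$
This function is upper semicontinuous and positively homogeneous of degree one. Interior estimates for (\ref{U}) give
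\begin{equation}\label{int}
|\nabla^kU(x)|\leq C_k\|U\|_{L^2(B(x,1))}\qquad\mbox{for large }|x|.
\end{equation}
Hence $h(x)\leq-\delta|x|$. Furthermore, if $\phi$ is continuous and $h<\phi$ on a compact subset of $\R^N\setminus\{0\}$, then $|\nabla^kU(\rho x)|\leq e^{\rho\phi(x)}$ on that set for all large $\rho$.

\begin{Lemma}\label{touch}
Let $g$ be smooth near $x_0\neq0$, and suppose that $g''(x_0)$ is nonnegative with kernel $\R x_0$. Assume that $h+g\leq0$ near $x_0$, with equality at $x_0$. Then there is $\zeta\in\C^N$ such that
$$
P(\zeta)=0,\qquad\im\zeta=\nabla g(x_0),\qquad\nabla P(\zeta)\in\C x_0 .
$$
\end{Lemma}

{\it Proof.} Suppose not. Then $g''(x_0)(\nabla P,\overline{\nabla P})>0$ on the compact set $\{P=0,\ \im\zeta=\nabla g(x_0)\}$. The same is true for $\ph=g-\e|x-x_0|^2$ if $\e>0$ is small. Write $P(\xi+i\nabla\ph(x))=p_1+ip_2$ with $p_1,p_2$ real. Their Poisson bracket is $\{p_1,p_2\}=\ph''(\nabla P,\overline{\nabla P})$. So for $\eta$ small and $\mu$ large,
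$$
\mu(p_1^2+p_2^2)+\{p_1,p_2\}\geq\langle\xi\rangle^8/C\qquad\mbox{on }B(x_0,3\eta)\times\R^N .
$$
We may also assume that $h+g\leq0$ on this ball and that $3\eta<|x_0|$.

Let $P_j$ be the Weyl quantization of $p_j(x,\xi/\rho)$. Then
$$\|(P_1+iP_2)v\|^2=\|P_1v\|^2+\|P_2v\|^2+(i[P_1,P_2]v,v),$$
and $e^{\rho\ph}P(D/\rho)e^{-\rho\ph}$ differs from $P_1+iP_2$ by an operator in $D/\rho$ with coefficients $O(1/\rho)$. G\aa rding's inequality therefore gives, for large $\rho$, the Carleman estimate
$$
\sum_{k\leq4}\|e^{\rho\ph}\rho^{-k}\nabla^kf\|\leq C\rho^{1/2}\|e^{\rho\ph}P(D/\rho)f\|,\qquad f\in C_c^\infty(B(x_0,2\eta)).
$$
Apply it to $U(\rho\,\cdot)$ multiplied by a cutoff equal to $1$ on $B(x_0,\eta)$. By (\ref{PU}), the term ${\cal W}U$ carries a factor $\rho^{1/2-7/4}$ and is absorbed. Derivatives of the cutoff are supported where $h+\ph\leq-\e\eta^2$. Thus
$$\|e^{\rho\ph}U(\rho\,\cdot)\|_{L^2(B(x_0,\eta))}\leq e^{-\e\eta^2\rho/2}$$
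for large $\rho$. By (\ref{int}) this implies $h(x_0)+g(x_0)<0$, a contradiction. \fin

\section{Absence of embedded eigenvalues}

Define the transverse decay rate
$$
\kappa=\sup\{\si\mid h(x)\leq-\si|y|\mbox{ for all }x\neq0\}\in[\delta,\infty].
$$
Our hypotheses are invariant under $y\mapsto-y$, so every statement about $y>0$ has a counterpart for $y<0$.

\begin{Lemma}\label{sector}
For each $K\geq1$ there are $R$ and $C$ such that, for all $\si\in[\delta/2,\kappa)$,
$$
|U(x',y)|\leq Ce^{-\si(\re y-R)}\qquad\mbox{for }x'\in\R^{N-1},\ y\in S:=\{|\im y|\leq K(\re y-R)\}.
$$
\end{Lemma}

{\it Proof.} Let ${\cal H}=(H^{N+1}\times H^N)(\R^{N-1},\C^2)$ and $W(y)=(U,\p_yU)(\cdot,y)$. For real $y>R_0$, (\ref{U}) becomes
$$
W'=\Gamma W+{\cal V}(y)W,\qquad\Gamma=\begin{pmatrix}0&1\\M_\omega(D',0)&0\end{pmatrix}.
$$
Take $R>r_K$. By Lemma \ref{ext}, ${\cal V}$ is holomorphic near $S$ with values in the bounded operators on ${\cal H}$, and $\|{\cal V}(y)\|\leq C(\re y)^{-5/4}$. A convex combination of $h\leq-\delta|x|$ and $h\leq-\si'|y|$, with $\si<\si'<\kappa$, shows that
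\begin{equation}\label{o}
\|W(y)\|_{\cal H}=o(e^{-\si y})\qquad\mbox{as }y\to+\infty .
\end{equation}

After a Fourier transform in $x'$ and a unitary diagonalization, $\Gamma$ acts by the matrices $\left(\begin{smallmatrix}0&1\\\la&0\end{smallmatrix}\right)$ with $\la=\la_\pm(\xi')$. The norm of ${\cal H}$ is equivalent to the one obtained by integrating $(1+|\la|)|u|^2+|u'|^2$ against $\langle\xi'\rangle^{2N}d\xi'$. Define a projection $\Pi$ as follows. Where $\la\geq\si^2$, it projects on $(1,-\sqrt\la)$ along $(1,\sqrt\la)$; elsewhere it is zero. Put $T_+(z)=e^{z\Gamma}\Pi$ and $T_-(s)=e^{-s\Gamma}(1-\Pi)$. Then, with $C$ independent of $\si\geq\delta/2$,
\begin{equation}\label{dich}
\|T_+(z)\|\leq Ce^{-\si\re z}\quad(z\in\C,\ \re z\geq0),\qquad\|T_-(s)\|\leq Ce^{\si s}\quad(s\geq0).
\end{equation}
Indeed, this is clear where $\la\geq\si^2$. Where $\la<\si^2$, including negative $\la$, we use that $|\cosh(s\sqrt\la)|$, $|\sinh(s\sqrt\la)|$ and $\si|\sinh(s\sqrt\la)/\sqrt\la|$ are at most $e^{\si s}$.

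Duhamel's formula and (\ref{o}) give, for real $y\geq R$,
\begin{equation}\label{duh}
W(y)=T_+(y-R)W(R)+\int_{[R,y]}T_+(y-z)({\cal V}W)(z)\,dz-\int_0^\infty T_-(s)({\cal V}W)(y+s)\,ds .
\end{equation}
Keep the first term fixed and regard (\ref{duh}) as an equation for a continuous function $S\to{\cal H}$ that is holomorphic in the interior. Use the norm $\sup_Se^{\si(\re y-R)}\|W(y)\|$. The first integral is taken along a straight segment. Both integrals preserve holomorphy, because $T_+$ is holomorphic for $\re z>0$. By (\ref{dich}) they define an operator of norm at most $CKR^{-1/4}$.

Fix $R$, independently of $\si$, so that this norm is at most $\frac12$. The solution then has norm at most $C\|W(R)\|$. The same contraction estimate on $[R,\infty)$ shows that it equals $W$ there. By the identity theorem its first component is the extension of $U$ given by Lemma \ref{ext}. The Sobolev embedding ends the proof. \fin

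\begin{Lemma}\label{cluster}
If $\kappa<\infty$, then $h(x)\leq-\kappa|x|$ for all $x\neq0$.
\end{Lemma}

{\it Proof.} On the slit plane ${\cal O}=\C\setminus\{it\mid t\in\R,\ |t|\geq1\}$ define
$$
u(z)=\limsup_{|x'|\to\infty,\ \tilde z\to z}\frac1{|x'|}\log|U(x',|x'|\tilde z)| .
$$
If $z$ ranges over a compact subset of ${\cal O}$, then $d(x',|x'|z)\geq2\eta|x'|$ for some $\eta>0$. So $(x',|x'|z)\in{\cal D}_{\eta|x'|,K}$ for some $K$ independent of $x'$. By Lemma \ref{ext}, the functions under the limit are therefore defined and subharmonic for large $|x'|$, and locally uniformly bounded above. Hence $u$ is subharmonic or identically $-\infty$.

Lemma \ref{sector}, with $K$ arbitrary and $\si\uparrow\kappa$, gives $u(z)\leq-\kappa|\re z|$ when $\re z\neq0$. The mean value inequality on discs extends this bound to all of ${\cal O}$.

The function $H(z)=\re\sqrt{1+z^2}$ is harmonic on ${\cal O}$ and vanishes on the slits. Also $H(z)-|\re z|\to0$ as $|z|\to\infty$. The maximum principle gives $u+\kappa H\leq0$. For a unit vector $e\in\R^{N-1}$ and real $z$ we get $h(e,z)\leq u(z)\leq-\kappa\sqrt{1+z^2}$. By homogeneity this proves the lemma for $x'\neq0$. For $x'=0$ it follows from the definition of $\kappa$. \fin

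{\it Proof of Theorem \ref{T1} (i).} If $\kappa=\infty$, letting $\si\to\infty$ in Lemma \ref{sector} shows that $w$ vanishes in a half-space. Since $|\Delta w|\leq C(|w|+|\nabla w|)$ and the exterior of a ball is connected, unique continuation gives $w=0$. We assume that $\kappa<\infty$ and derive a contradiction.

\medskip
{\it Step 1. Choice of test functions.} By Lemma \ref{cluster}, $h+\kappa|y|<0$ on the unit sphere, except perhaps at $\pm e_N$. If this held at both poles too, upper semicontinuity would allow us to increase $\kappa$. So we may assume that $h(e_N)=-\kappa$.

Let $s_0$ be the minimum point of $\ell(s)=s^2+1+\sqrt{1+(\omega+cs)^2}$. Since $c\neq0$,
\begin{equation}\label{b}
b:=\tfrac12\ell''(s_0)=1+\tfrac12c^2\big(1+(\omega+cs_0)^2\big)^{-3/2}>1 .
\end{equation}
Fix $a,a'$ with $\kappa/b<a<a'<\kappa$. By Lemma \ref{cluster}, $h(z,1)\leq-\kappa-\frac{a'}2|z|^2$ on a small closed ball around $0$ in $\R^{N-1}$. For $\e>0$, let $m_\e$ be the maximum of $h(z,1)+\frac a2|z|^2+\e z_1$ on this ball, attained at $z^\e$. Then
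$$
-\kappa\leq m_\e\leq-\kappa-\tfrac12(a'-a)|z^\e|^2+\e z_1^\e .
$$
Consequently
\begin{equation}\label{z}
z_1^\e\geq0,\qquad z^\e\to0,\qquad m_\e\to-\kappa\qquad\mbox{as }\e\to0 .
\end{equation}
By homogeneity, for small $\e$ the function $g(x)=\frac{a|x'|^2}{2y}+\e x_1-m_\e y$ satisfies the hypotheses of Lemma \ref{touch} at $(z^\e,1)$. We obtain $\zeta^\e\in\C^N$ with
\begin{equation}\label{zeta}
P(\zeta^\e)=0,\qquad\im\zeta^\e=\big(az^\e+\e e_1,\ -m_\e-\tfrac a2|z^\e|^2\big),\qquad\nabla P(\zeta^\e)\in\C(z^\e,1).
\end{equation}

{\it Step 2. The limit of $\zeta^\e$.} As $P$ is elliptic, the $\zeta^\e$ are bounded. Any limit point $\zeta$ satisfies $P(\zeta)=0$, $\im\zeta=\kappa e_N$ and $\nabla'P(\zeta)=0$. Thus $\zeta'$ is real. By (\ref{P}), $\zeta_N^2$ is real, so $\zeta_N=i\kappa$. Exactly one of the two factors in (\ref{P}) vanishes at $\zeta$. Hence $\zeta'$ is a critical point of $\la_+$ or of $\la_-$, with critical value $\kappa^2>0$. By (\ref{crit}) it is $\la_+$. Therefore $\zeta^\e\to\zeta=s_0e_1+i\kappa e_N$.

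\medskip
{\it Step 3. Conclusion.} Near $\zeta$, the polynomial $P$ is a nonvanishing holomorphic multiple of $\ell(\xi_1)+\xi_2^2+\dots+\xi_N^2$. The last condition in (\ref{zeta}) thus gives $\ell'(\zeta_1^\e)=2\zeta_N^\e z_1^\e$. Since $\ell'(\zeta_1^\e)=(2b+o(1))(\zeta_1^\e-s_0)$, we get
$$\zeta^\e_1-s_0=(i\kappa/b+o(1))\,z_1^\e .$$
Taking imaginary parts and using (\ref{zeta}) and (\ref{z}), we find
$$
\e=(\kappa/b-a+o(1))\,z_1^\e\leq0
$$
for small $\e$. This is a contradiction. \fin

{\it Proof of Theorem \ref{T1} (ii).} We follow Agmon's method \cite{Ag}. Since $A$ is real, we may assume that $\omega>0$. For $z=i\omega'$ we have $z-A=J(L-zJ)$ and
\begin{equation}\label{gauge}
e^{-\theta J}(L-zJ)e^{\theta J}=M_{\omega'}(D)+{\cal S}.
\end{equation}
Here ${\cal S}$ is a symmetric first order operator independent of $z$. By Lemma \ref{decay}, its coefficients and their derivatives are $O(\jx^{-7/4})$. With $\Omega=|\xi|\sqrt{|\xi|^2+2}$,
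$$\det M_{\omega'}=(\Omega-c\xi_1-\omega')(\Omega+c\xi_1+\omega').$$
In particular, $z-A:H^{s+2}\to H^s$ is Fredholm of index zero when $\re z\neq0$.

For $\omega'$ near $\omega$ the second factor does not vanish. The surface $\Sigma=\{\xi\in\R^N\mid P(\xi)=0\}$ is a compact regular level set of $\Omega-c\xi_1$ and avoids the origin. Away from $\Sigma$, the matrix $M_{\omega'}^{-1}$ is a smooth symbol of order $-2$. So the trace theorem and the Plemelj formula show, as in \cite{Ag}, that
$$M_{\omega'}(D)^{-1}:\jx^{-3/4}L^2\to\jx^{3/4}H^2$$
has norm limits $R_\pm$ as $\omega'\to\omega$ with $\pm\im\omega'>0$. With the unitary Fourier transform,
\begin{equation}\label{flux}
\im(R_\pm f,f)=\pm\pi\int_\Sigma(\adj M_\omega\hat f)\cdot\overline{\hat f}\ \frac{dS}{|\nabla P|}.
\end{equation}

The operator $R_\pm{\cal S}$ is compact on $\jx^{3/4}H^2$. Suppose that $v+R_\pm{\cal S}v=0$, and let $f={\cal S}v$. Then $\jx f\in L^2$, so $\hat f\in H^1$. Also $(R_\pm f,f)=-(v,{\cal S}v)$ is real. Since $\adj M_\omega\geq0$ on $\Sigma$, (\ref{flux}) shows that $\adj M_\omega\hat f$ vanishes on $\Sigma$. Hardy's inequality gives $\hat v=-P^{-1}\adj M_\omega\hat f\in L^2$. By (\ref{gauge}) and part (i), $v=0$.

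Thus $1+R_\pm{\cal S}$ is invertible. Hence $(1+M_{\omega'}(D)^{-1}{\cal S})^{-1}M_{\omega'}(D)^{-1}$ stays bounded between the weighted spaces as $\omega'\to\omega$, which proves (ii). \fin

\section{The linearized flow}

In this section we combine Theorem \ref{T1} with Pontryagin space arguments of the kind used in \cite{LZ}.

\begin{Lemma}\label{frame}
(i) The form $\Bo$ is the sum of a bounded coercive form and a compact form on $X$. The functionals $dQ_j(\psi)w=2\int\langle J\p_j\psi,w\rangle$ extend continuously to $X$.

(ii) The operator $A$ is bounded from $X$ to $H^{-1}$. The group $e^{tA}$ extends to a strongly continuous group on $X$ that preserves $\Bo$ and $\To$.
\end{Lemma}

{\it Proof.} (i) The field $e^{2\al}(2\nabla\theta+ce_1)$ is divergence free outside $B_0$. Integration by parts gives, for $w\in C_c^\infty(\R^N,\R^2)$,
$$
\Bo(w)=\int e^{2\al}\Big(|\nabla U|^2+2u_1(2\nabla\theta+ce_1)\cdot\nabla u_2-2e^{2\al}F'(e^{2\al})u_1^2\Big)dx+\int_{B_0}\langle\Theta U,U\rangle\,dx,
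$$
where $\Theta$ is a bounded matrix function. Since $Z\to0$ at infinity, this differs by a compact form from
$$\int e^{2\al}\big(|\nabla U|^2+2cu_1\p_1u_2+2u_1^2\big)\,dx+\int_{B_0}u_2^2\,dx,$$
which is coercive because $c^2<2$. Outside $B_0$ we have
$$\langle J\p_j\psi,w\rangle=-e^{2\al}u_1\p_j\theta+\tfrac12u_2\,\p_j(e^{2\al}-1).$$
An integration by parts in the last term shows that $dQ_j(\psi)$ is continuous.

(ii) The first claim follows from (i), as $H^1$ embeds continuously and densely in $X$. On each $H^s$, the operator $A$ is a bounded perturbation of a skew-adjoint operator with domain $H^{s+2}$. It therefore generates a group, and $\int_0^te^{\tau A}d\tau$ maps $H^{-1}$ to $H^1$, strongly continuously in $t$. The formula $e^{tA}w=w+\int_0^te^{\tau A}Aw\,d\tau$ gives the extension to $X$. The form $\Bo$ is conserved because $J$ is skew, and $dQ_j(\psi)$ is conserved because $L\p_j\psi=0$. \fin

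By (i), $n(\psi)$ and $\dim\Ko$ are finite. The complexification ${\cal P}$ of $\To/\Ko$ is a Pontryagin space with $n(\psi)$ negative squares. The induced group preserves its form, so the generator is skew-adjoint for that form. We use two classical facts about a skew-adjoint operator in a Pontryagin space with $n$ negative squares; see \cite[Chapter IX]{Bo}.

\smallskip
(a) It has finitely many eigenvalues off the imaginary axis, all of finite multiplicity. The sums of the generalized eigenspaces for the right and the left half-plane have the same dimension. The form vanishes on each of these two spaces and is nondegenerate on their sum.

(b) (Pontryagin's theorem.) Its domain contains an invariant subspace of dimension $n$ on which the form is nonpositive.

\medskip
{\it Proof of Theorem \ref{T2} (i) and (ii).} For $w\in\To$ we have $w\in\Ko$ if and only if $Lw$ is a combination of the $J\p_j\psi$. Thus
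\begin{equation}\label{K}
\Ko=\{w\in\To\mid Aw\in{\rm span}(\p_1\psi,\dots,\p_N\psi)\}\subset\Go .
\end{equation}
A generalized eigenvector in $X$ for a nonzero eigenvalue lies in $AX\subset H^{-1}$, hence in every $H^s$ by ellipticity. It belongs to $\To$, because $dQ_j(\psi)\circ A=0$. Similarly, $Aw$ lies in every $H^s$ if $w\in\Go$, and $A\Go\subset\Go$.

Since $A$ is nilpotent on the finite dimensional space $\Ko$, passing to ${\cal P}$ does not change the generalized eigenspaces for nonzero eigenvalues. The generalized kernel in ${\cal P}$ is $\Go/\Ko$. By Theorem \ref{T1}, there is no nonzero imaginary eigenvalue in ${\cal P}$.

A Jordan chain of length $2j$ at $0$ in ${\cal P}$ contains $j$ vectors on whose span $\Bo$ vanishes, so $j\leq n(\psi)$. Hence $A$ is nilpotent on $\Go$. Its kernel there lies in $\Ko$, and therefore $\dim\Go<\infty$.

Let $k=\dim X_u$. By (a), $\Bo$ has signature $(k,k)$ on $X_u+X_s$. The orthogonal complement ${\cal P}_c$ of this space in ${\cal P}$ is an invariant Pontryagin space with $n(\psi)-k$ negative squares. It contains $\Go/\Ko$, and the only possible eigenvalue in it is zero.

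By (b), ${\cal P}_c$ has an invariant nonpositive subspace ${\cal M}$ of dimension $n(\psi)-k$. Necessarily ${\cal M}\subset\Go/\Ko$. A vector $v\in{\cal P}_c$ orthogonal to ${\cal M}$ with $\Bo(v)<0$ would span with ${\cal M}$ a nonpositive subspace of larger dimension, which is impossible. Hence
\begin{equation}\label{pos}
\Bo\geq0\quad\mbox{on }\ \Yo:=(\Go+X_u+X_s)^\perp .
\end{equation}
The space $\Go^\perp$ is the orthogonal sum of $X_u+X_s$ and $\Yo$. So the Morse index of $\Bo$ on it is $k$, which proves (i).

Let $\psi$ be nondegenerate, and suppose that $w\in\Go$ and $Aw\in\Ko$. Since $Aw\in H^{-1}$ and $J\psi\notin H^{-1}$, the function $Aw$ is a combination of the $\p_j\psi$. By (\ref{K}), $w\in\Ko$. Induction gives $\Go=\Ko$. Thus $\Go^\perp=\To$, and (ii) follows from (i). \fin

{\it Proof of Theorem \ref{T3}.} For (i) let $\Yo$ be as in (\ref{pos}); for (ii) let $\Yo=\To$. In both cases $\Yo$ is a closed invariant subspace of finite codimension in $X$, and $\Bo\geq0$ on $\Yo$. The null space $\Yo_0$ of $\Bo|_\Yo$ lies in $\Go$. In case (ii) this is (\ref{K}). In case (i) it holds because $\Yo^\perp=\Go+X_u+X_s$ and $\Bo$ is nondegenerate on $X_u+X_s$. By Lemma \ref{frame}, $\Bo^{1/2}$ is equivalent to the quotient norm on $\Yo/\Yo_0$, and $e^{tA}$ induces a unitary group on this Hilbert space.

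The set $C_c^\infty\cap\Yo$ is dense in $\Yo$, since the codimension is finite. For $f$ in this set,
$$
\int_0^\infty e^{-zt}\,\Bo(e^{tA}f,f)\,dt=((z-A)^{-1}f,Lf).
$$
This holds first for large $\re z$, and then by analytic continuation for all $\re z>0$ other than the finitely many eigenvalues. By Theorem \ref{T1} (ii), the right side is bounded near each $i\omega\neq0$. Stone's formula shows that the spectrum of the unitary group is absolutely continuous away from zero.

A vector fixed by the group is represented by some $w$ with $Aw\in\Yo_0$, hence by an element of $\Go$. The Riemann-Lebesgue lemma now gives $g(t)\in\Go$ such that $v(t)=e^{tA}w-g(t)\rightharpoonup0$ in $X$. We may take $g(t)$ to be the $X$-orthogonal projection of $e^{tA}w$ on $\Go$, and then $\|v(t)\|_X\leq C\|w\|_X$.

If $w\in C_c^\infty\cap\Yo$, then $Aw\in\Yo$, so $Av(t)$ is bounded in $X$ modulo $\Go$. It is also bounded in $H^{-1}$. As $\dim\Go<\infty$, it is bounded in $X$. Therefore $v(t)$ is bounded in $H^2_{loc}$ and tends to zero in $H^1_{loc}$. Density extends this to all $w\in\Yo$.

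Finally, let $\psi$ be a local minimizer of $E$ at fixed $Q_1$. The second order Lagrange condition in finite dimensional subspaces of $\psi+C_c^\infty$ gives $\Bo\geq0$ on $C_c^\infty\cap\ker dQ_1(\psi)$. By density, $n(\psi)=0$. \fin

\section{Orbital instability}

{\it Proof of Theorem \ref{T2} (iii).} We use approximate solutions of high order, as in Grenier \cite{Gre}. The function $(\psi+w)(t,x+cte_1)$ solves (\ref{nls}) if and only if
\begin{equation}\label{nl}
\p_tw=Aw+{\cal N}(w),
\end{equation}
where ${\cal N}:H^s\to H^s$ is smooth and vanishes to second order at $0$.

Let $\la$ be an eigenvalue with maximal real part $\nu>0$. Let $w_{10}$ be an eigenfunction, chosen real if $\la$ is real, and put $w_{01}=\overline{w_{10}}$. If $\re z>\nu$, the operator $z-A:H^{s+2}\to H^s$ is injective and has index zero, so it is invertible. Expanding ${\cal N}$ by Taylor's formula, we can therefore determine recursively $w_{jk}=\overline{w_{kj}}$ such that
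$$
w_{app}(t)=\sum_{1\leq j+k\leq m}e^{(j\la+k\bar\la)t}w_{jk}
$$
solves (\ref{nl}) for $t\leq0$ up to an error $O(e^{(m+1)\nu t})$ in $H^s$.

We have $\|e^{tA}\|_{H^s\to H^s}\leq e^{C_s|t|}$. Choose $m$ with $(m+1)\nu>C_s$. For $t_0$ very negative, Duhamel's formula from $-\infty$ for $v=w-w_{app}$ is a contraction on a ball for the norm $\sup_{t\leq t_0}e^{-(m+1)\nu t}\|v(t)\|_{H^s}$. This gives a solution $w\not\equiv0$ of (\ref{nl}) on $(-\infty,t_0]$ that tends to zero in $H^s$ as $t\to-\infty$.

We take $\psi+w(t)$, with $t\to-\infty$, as initial data. It remains to show that $\psi+w(t_0)$ has positive $d_0$-distance from the orbit of $\psi$. Suppose not. Along a minimizing sequence the translations stay bounded, since otherwise the gradients would converge strongly and also tend weakly to zero. So there are $\tilde\psi$ in the orbit and $k\in\C$ such that
$$\psi+w(t_0)=\tilde\psi+k,\qquad|\tilde\psi+k|=|\tilde\psi| .$$
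If $k=0$, then $w(t_0)$ is an equilibrium of (\ref{nl}). By uniqueness $w$ is constant in time, hence zero, a contradiction.

If $k\neq0$, then $\tilde\psi$ takes its values in a line. After a change of phase, $\tilde\psi=k_0+if$ with $k_0\in\R$ and $f$ real. The real part of (\ref{tw}) is $c\,\p_1f=k_0F(k_0^2+f^2)$. This is a scalar autonomous equation, so $f$ is monotone in $x_1$. By Lemma \ref{decay}, $f$ has a single limit at infinity. Hence $\tilde\psi$ is constant, again a contradiction. \fin

\end{document}
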